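\documentclass[a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pt}{\mathit{pt}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\SH}{\mathit{SH}}
\newcommand{\CO}{\mathit{CO}}
\newcommand{\OC}{\mathit{OC}}
\begin{document}
\title{\textbf{Disjoinable Lagrangian tori and the quantum connection}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the number of disjoinable monotone Lagrangian tori in a monotone symplectic manifold, closed or completed from a stable filling, in terms of the classical cup product with $c_1$. The potential of each torus must have a nondegenerate critical point, but nothing is assumed about quantum or symplectic cohomology. This strengthens a theorem of Y.~Li on Lefschetz domains. The same method shows that in many Fano manifolds, including all toric ones, any two monotone Lagrangian tori intersect, whether or not their Floer cohomology vanishes.
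\end{abstract}

\section{Introduction}

\subsection{Motivations and related works}

Floer theory limits the number of Lagrangian submanifolds that can be made pairwise disjoint by Hamiltonian isotopies. The basic mechanism is due to Entov--Polterovich \cite{ep}, and Seidel recast it using open-closed maps \cite[Section 1d]{se}. When quantum cohomology is semisimple, a Lagrangian with nonzero Floer cohomology occupies one of its field factors, and disjoint Lagrangians cannot occupy the same factor.

Y.~Li carried this over to the completion $M$ of a stable symplectic filling. He calls the filling a \textit{Lefschetz domain} if two conditions hold. First, $\SH^\ast(M)$ is semisimple and is the localization of $\mathit{QH}^\ast(M)$ at $c_1$. Second, for some $1\le k\le n-1$ the boundary has no rational cohomology in degree $2k$, and $c_1^{\star k}\in H^{2k}(M)$.

\begin{theorem}[Li {\cite[Theorem 1.2]{li}}]\label{theorem:li}
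Let $L_1,\dots,L_r$ be pairwise disjoinable closed monotone Lagrangians, oriented and spin, in the completion $M$ of a monotone Lefschetz domain. Suppose that $m_0(L_i)\neq0$, that $\HF^\ast(L_i,L_i)\neq0$, and that the point class of $L_i$ is a Floer cocycle. Then $r\le\dim\SH^0(M)$.
\end{theorem}

For closed manifolds, the relation between Lagrangians and factors of quantum cohomology has since been developed by Sanda \cite{sa}, J.~Smith \cite{sm} and Abouzaid--Fukaya--Oh--Ohta--Ono \cite{afooo}. In particular, an isolated critical point of the potential of a monotone torus splits off a factor, even if the whole ring is not semisimple. For quasi-states on convex manifolds, see Lanzat \cite{la}. The bounds that come from this approach count idempotents, and they do not see Lagrangians whose Floer cohomology vanishes.

Two results suggest that tori obey stronger constraints. Tonkonog \cite{to} proved that the potentials of all monotone tori in a closed monotone manifold have the same periods. Faisal--Li \cite{fl} for $\mathbb{CP}^n$, and Faisal \cite{fa} for closed monotone toric manifolds, proved that every monotone torus meets the monotone toric fibre. These results do not decide whether two arbitrary monotone tori meet, or whether such a torus can be displaced. As noted in \cite{fa}, it is not known whether it must carry a local system with nonzero Floer cohomology.

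Here we replace the quantum ring by the quantum connection. We show that a torus occupies a globally defined subconnection, and that disjoint tori occupy orthogonal ones. A subconnection usually involves many idempotents. It can also be examined in the classical limit, where only topology remains.

\subsection{New results}

Throughout, $M$ is a connected symplectic $2n$-manifold, either closed or the completion of a stable filling, with $\omega=c_1\neq0$ on $\pi_2(M)$. Lagrangians are closed, connected, oriented, spin and monotone, so $\omega=\mu/2$ on $\pi_2(M,L)$. We work over $\C$. A \textit{brane} is a Lagrangian with a rank one local system. The potential of a torus $L$ is the Laurent polynomial $W_L=\sum_{v\in H_1(L;\Z)}n_vz^v$, where $n_v$ counts the Maslov index 2 discs of boundary class $v$ through a point.

Let $Q$ be the even quantum cohomology ring, with the Novikov variable set to 1. Let $Q_\lambda$ be the generalized $\lambda$-eigenspace of $c_1\star$, and let $Q_{\neq0}$ be the sum of those with $\lambda\neq0$. Put
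\begin{equation}
I=\mathrm{im}\big(H^\ev_c(M)\to H^\ev(M)\big),\qquad \nu(M)=\dim\ker\big(c_1\cup:I\to I\big).
\end{equation}
Thus $\nu(M)$ is the number of Jordan blocks of the classical cup product with $c_1$ on $I$.

\begin{theorem}\label{theorem:main}
Let $(L_1,\xi_1),\dots,(L_r,\xi_r)$ be branes with nonzero self-Floer cohomology, such that the $L_i$ are pairwise disjoinable by Hamiltonian isotopies. Put $\lambda_i=m_0(L_i,\xi_i)$.
\begin{itemize}
\item[(a)] Suppose that $\lambda_i\neq0$ and $Q_{\lambda_i}$ is semisimple for every $i$. If $c_1$ is divisible by $N$ in $H^2(M;\Z)$, then $r\le\frac1N\dim Q_{\neq0}$.
\item[(b)] Suppose that each $L_i$ is a torus whose potential has a nondegenerate critical point. For tori this is automatic under the hypothesis of (a). Then
\[r\le\nu(M).\]
\end{itemize}
\end{theorem}

Part (a) follows the established line of argument. It shows that Theorem \ref{theorem:li} needs neither the condition on the boundary nor the condition on the point class. Part (b) is the main result: it assumes no semisimplicity, and its bound involves no holomorphic curves.

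\begin{corollary}\label{corollary:lefschetz}
In the completion of a monotone Lefschetz domain, there are at most $\frac1N\dim\SH^0(M)$ pairwise disjoinable branes with $m_0\neq0$ and nonzero Floer cohomology. If they are tori, there are also at most $\nu(M)$ of them.
\end{corollary}
\begin{proof}
By definition, $Q_{\neq0}\cong\SH^0(M)$ and this ring is semisimple.
\end{proof}

For the blow-up of $\C^n$ at $k$ points, the bound drops from $k(n-1)$ to the optimal value $k$. Section \ref{section:examples} gives this and other examples.

For closed manifolds one can often drop every assumption on the tori. Write $[g]_0$ for the constant term of a Laurent polynomial $g$. Let $G_M(q)=1+\sum_{d\ge2}\langle\psi^{d-2}\pt\rangle_dq^d$ be the quantum period.

\begin{definition}\label{definition:mirror}
A positive mirror of a closed $M$ is a real Laurent polynomial $f$ in $n$ variables with $G_M=[e^{qf}]_0$, whose nonconstant terms have positive coefficients and whose Newton polytope contains the origin in its interior.
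\end{definition}

\begin{theorem}\label{theorem:fano}
If $M$ is closed and has a positive mirror, then any two monotone Lagrangian tori in $M$ intersect. In particular, none of them is displaceable.
\end{theorem}

\begin{corollary}\label{corollary:fano}
Any two monotone Lagrangian tori intersect in a toric Fano manifold, a del Pezzo surface, a Fano complete intersection in projective space, a Grassmannian, a Fano threefold with very ample anticanonical bundle, or a product of these, taken with its monotone K\"ahler form.
\end{corollary}

Both theorems rest on one construction. For a torus $L$ with potential $W$, let $R=\C[z_1^{\pm1},\dots,z_n^{\pm1},u,q]$ with $\deg u=\deg q=2$, and let $\theta_i=z_i\partial_{z_i}$. Define
\begin{equation}
\G_L=R\big/\mathrm{span}\{u\,\theta_ig+q(\theta_iW)g:\ g\in R,\ 1\le i\le n\}.
\end{equation}
Let $\star_q$ be the quantum product with spheres weighted by $q^{c_1}$. Let $\sum_\alpha a_\alpha\otimes a_\alpha'\in H^\ev(M)^{\otimes2}$ represent the intersection form on $H_\ev(M)$.

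\begin{theorem}\label{theorem:rho}
There is a graded $\C[u,q]$-linear map $\rho_L:H^\ev(M)[u,q]\to\G_L$ with the following properties.
\begin{itemize}
\item[(i)] It is invariant under Hamiltonian isotopy, and $\rho_L(a)\equiv a(\pt)$ modulo $q$ for $a\in H^\ev(M)$.
\item[(ii)] $\rho_L\circ(uq\partial_q+c_1\star_q)=(uq\partial_q+qW)\circ\rho_L$.
\item[(iii)] Suppose that $L_1\cap L_2=\emptyset$, and write $u_i$ for the variable $u$ of $\G_{L_i}$. Then $\sum_\alpha\rho_{L_1}(a_\alpha)\otimes\rho_{L_2}(a'_\alpha)$ is divisible by $u_1+u_2$ in $\G_{L_1}\otimes_{\C[q]}\G_{L_2}$.
\item[(iv)] Let $z$ be a critical point of $W$ at which the closed-open map has the form $\CO(a)=\chi(a)\cdot1$. Then the value of $\rho_L(a)$ at $z$, with $u=0$ and $q=1$, is $\chi(a)$.
\end{itemize}
\end{theorem}

Equivariant maps compatible with connections have been studied by Hugtenburg \cite{hu} and Pomerleano--Seidel \cite{ps}. What matters here is that $\rho_L$ and the relation (iii) are \textit{polynomial} in $u$, with no completion. This comes from the boundedness of the homology of the free loop space of a torus. Viewing discs as chains in the loop space is Fukaya's idea \cite{fu}; see also \cite{sli}. The proof of (ii) uses a moving marked point as in Seidel--Wilkins \cite{sw}. The proof of (iii) is an equivariant form of the annulus argument of Biran--Cornea \cite{bc}.

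We do not prove that monotone tori in Fano manifolds have nonzero Floer cohomology. Nor do we treat the integral or aspherical Lagrangians allowed in \cite{fa}.

\subsection{Contents}

Section \ref{section:basic} recalls the standard structures and proves Theorem \ref{theorem:main}(a). Section \ref{section:rho} proves Theorem \ref{theorem:rho}. Section \ref{section:app} deduces Theorems \ref{theorem:main}(b) and \ref{theorem:fano} and gives examples.

\section{Basic structures}\label{section:basic}

\subsection{Quantum cohomology}

All almost complex structures are tame. If $M$ is not closed, they agree outside a compact set with a fixed one that is admissible in the sense of \cite[Definition 2.3]{li}. The maximum principle \cite[Lemma 2.2]{li} then confines nonconstant spheres, and curves with boundary on given Lagrangians, to a compact subdomain. We use no other property of the end.

Let $j:H_\ev(M)\cong H^\ev_c(M)\to H^\ev(M)$ be the natural map. Its image is $I$, and the intersection form is $\langle x,y\rangle=y(jx)$. We make $H_\ev(M)$ a $Q$-module by $(a\star x)(b)=x(a\star b)$. Then $j$ is a module map.

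\begin{lemma}\label{lemma:j}
For $\lambda\neq0$, the map $j$ takes the generalized $\lambda$-eigenspace of $c_1\star$ in $H_\ev(M)$ isomorphically onto $Q_\lambda$.
\end{lemma}
\begin{proof}
Nonconstant spheres stay in a compact set, so their three-point invariants are given by ordinary homology classes of $M^3$. Hence $c_1\star a-c_1\cup a\in I$ for every even $a$. So $c_1\star$ acts nilpotently on $\mathrm{coker}\,j$. It also acts nilpotently on the dual space, which is $\ker j$.
\end{proof}

\subsection{Open-closed maps}

Write $\HF(L,\xi)$ for the self-Floer cohomology of a brane. We use the following known facts; see \cite{bc,rs,sh}, and \cite[Section 2]{li} for stable fillings.
\begin{itemize}
\item[(F1)] There is a unital $\Z/2$-graded algebra map $\CO:\mathit{QH}^\ast(M)\to\HF(L,\xi)$. It takes values in the graded centre, and $\CO(c_1)=m_0(L,\xi)\cdot1$.
\item[(F2)] The map $\OC:\HF(L,\xi)\to H_\ast(M)$ is, up to sign, the transpose of $\CO$ under Poincar\'e duality for $\HF(L,\xi)$. Its image $O(L,\xi)$ is therefore the annihilator of $\ker\CO$.
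\item[(F3)] (Cardy relation.) One has $\langle\OC(a),\OC(b)\rangle=\pm\mathrm{Str}\big(x\mapsto(-1)^{|b||x|}bxa\big)$, the supertrace being taken on $\HF(L,\xi)$. If $L_1$ and $L_2$ are disjoinable, then $\langle O(L_1,\xi_1),O(L_2,\xi_2)\rangle=0$.
\item[(F4)] For a torus, $\HF(L,z)\neq0$ exactly when $z$ is a critical point of $W_L$. In that case it is the Clifford algebra of a nonzero multiple of the Hessian \cite{ch,bc2}.
\end{itemize}

The next lemma is a form of an observation of Sanda \cite{sa}.

\begin{lemma}\label{lemma:morse}
Let $z$ be a critical point of the potential of a torus $L$. The intersection form is nonzero on $O(L,z)$ if and only if $z$ is nondegenerate. In that case $\CO(a)=\chi(a)\cdot1$ for a class $\chi\in H_\ev(M)$ with $\langle\chi,\chi\rangle\neq0$.
\end{lemma}
\begin{proof}
Let $B=\HF(L,z)$. Suppose that the Hessian has a nonzero null vector $y$. Multiplication by $y$ is an odd isomorphism $B/yB\to yB$ which intertwines the maps in (F3). So all their supertraces vanish.

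Suppose that the Hessian is nondegenerate. Then $B$ is a central simple superalgebra. The maps in (F3) span $\mathrm{End}(B)$, so one of them has nonzero supertrace. The graded centre of $B$ is $\C$, so $\CO(a)=\chi(a)\cdot1$, and $O(L,z)=\C\chi$ by (F2).
\end{proof}

\subsection{Proof of Theorem \ref{theorem:main}(a)}\label{section:pfa}

Let $(L,\xi)$ be one of the branes and put $\lambda=m_0(L,\xi)$. By (F1), $\CO$ kills $Q_{\lambda'}$ for $\lambda'\neq\lambda$. Hence $\CO(e)\neq0$ for some primitive idempotent $e\in Q_\lambda$. By semisimplicity $eQ=\C e$, so we can define $\chi_e\in H_\ev(M)$ by $a\star e=\chi_e(a)e$.

If $a$ is even and $\CO(a)=0$, then $\chi_e(a)\CO(e)=0$. Thus $\chi_e\in O(L,\xi)$ by (F2). Since $e\star\chi_e=\chi_e$, Lemma \ref{lemma:j} shows that $j\chi_e$ is a nonzero multiple of $e$. Therefore $\langle\chi_e,\chi_e\rangle\neq0$. By (F3), two disjoinable Lagrangians cannot give the same $e$. If $L$ is a torus, Lemma \ref{lemma:morse} shows that $\xi$ is a nondegenerate critical point, as asserted in (b).

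The class $\mu/2\in H^2(M,L;\Z)$ maps to $c_1$. So modulo $N$ it is the coboundary of some $\kappa\in H^1(L;\Z/N)$. For $\eta^N=1$, replacing $\xi$ by $\xi\eta^\kappa$ multiplies the weight of each disc by $\eta^{\mu/2}$. The new pearl complex is isomorphic to the old one, by rescaling generators according to their degree, and the new value of $m_0$ is $\eta\lambda$. Rescaling by degree also gives $Q_{\eta\lambda}\cong Q_\lambda$. So each $L_i$ gives at least $N$ primitive idempotents of $Q_{\neq0}$, and $Nr\le\dim Q_{\neq0}$.\qed

\subsection{The quantum connection}\label{section:connection}

For $u=\pm1$, the dual of $uq\partial_q+c_1\star_q$ is the connection $\nabla^\pm=\pm q\partial_q-c_1\star_q$ on $H_\ev(M)$. It has a simple pole at $q=0$ with nilpotent residue. So its flat sections are
\begin{equation}\label{eq:flat}
\Phi^\pm(q)\,q^{\pm c_1}\alpha,\qquad\alpha\in H_\ev(M),
\end{equation}
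where $c_1$ acts by cap product and $\Phi^\pm$ is a convergent power series with $\Phi^\pm(0)=\mathrm{id}$. For closed $M$ one has $(\Phi^+\pt)(1)=G_M$; see \cite{ggi}.

The pairing of a $\nabla^+$-flat section with a $\nabla^-$-flat section is constant. Its part without logarithms gives
\begin{equation}\label{eq:unitary}
\langle\Phi^+\alpha,\Phi^-\beta\rangle=\langle\alpha,\beta\rangle.
\end{equation}

Let $V\subset H_\ev(M)\otimes\C(q)$ be a $\nabla^\pm$-invariant subspace. Its flat sections are the sections (\ref{eq:flat}) with $\alpha$ in some subspace $\A\subset H_\ev(M)$. This subspace is invariant under the monodromy, and hence under $c_1\cap$. It follows that
\begin{equation}\label{eq:limit}
V\otimes\C((q))=\Phi^\pm\big(\A\otimes\C((q))\big).
\end{equation}
We call $\A$ the \textit{classical limit} of $V$.

\section{The equivariant closed-open map}\label{section:rho}

Fix an identification $L=\R^n/\Z^n$. We would like to integrate constant forms on $L$ over moduli spaces of discs. To avoid questions of convergence, we count intersections with simplices instead, and pass to constant forms algebraically.

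\subsection{Chains on a torus}

For $\T=\R^m/\Z^m$, let $\mathcal{P}_\ast(\T)$ be the complex of currents spanned by the images of affine simplices with rational vertices. It computes $H_\ast(\T)$. Put
\[C_d(\T)=\mathrm{Hom}(\mathcal{P}_{m-d}(\T),\C).\]
We think of its elements as $d$-chains. Indeed, a map from an oriented $d$-manifold defines one, by intersection numbers, if it is transverse to all rational simplices and meets those of complementary dimension finitely often.

Let $\hat\T=\R/\Z\times\T$ and $v\in\Z^m$. Besides $\partial$, we use three operations on chains:
\begin{itemize}
\item the sweep $\ell_vX=\{x+sv:s\in\R/\Z,\ x\in X\}$;
\item the graph sweep $b_vX=\{(s,x+sv):s\in\R/\Z,\ x\in X\}\subset\hat\T$;
\item the pushforward $\pi_\ast$ under the projection $\hat\T\to\T$.
\end{itemize}
They are defined on $C_\ast$ by transposing, respectively, the sweep of a simplex, its pushforward under $(s,x)\mapsto x-sv$, and its preimage under $\pi$. Signs are chosen to agree with those for ordinary chains, the circle factor coming first. The $\ell_v$ anticommute with each other, the $\ell_v$ and $b_v$ anticommute with $\partial$, and
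\begin{equation}\label{eq:relations}
\ell_{\gamma+v}\ell_v=\ell_\gamma\ell_v,\quad
\ell_{(0,\gamma)}b_v=\ell_{(1,\gamma+v)}b_v=-b_v\ell_\gamma,\quad
\pi_\ast b_v=\ell_v,\quad\pi_\ast\ell_{(k,\gamma)}=\ell_\gamma\pi_\ast.
\end{equation}

Integration of constant forms gives a quasi-isomorphic subcomplex $\Lambda(\T)\cong\Lambda^\ast\C^m$ of $C_\ast(\T)$. These subcomplexes are preserved by all the operations. If $e$ is the first basis vector for $\hat\T$, then on them
\[\partial=0,\qquad\ell_v=v\wedge,\qquad b_v=(e+v)\wedge,\qquad\pi_\ast(X'+e\wedge X'')=X'.\]

Now let $K=C_\ast(L)\otimes R$, with the $\C[u,q]$-linear differential
\begin{equation}
D(z^\gamma X)=z^\gamma(\partial+u\ell_\gamma)X+q\sum_vn_vz^{\gamma+v}\ell_vX.
\end{equation}
Define $\hat D$ on $\hat K=C_\ast(\hat L)\otimes R$ by the same formula, with $\ell_{(1,\gamma)}$ and $\ell_{(0,v)}$ in place of $\ell_\gamma$ and $\ell_v$. Put $b=\sum_vn_vz^vb_v$. By (\ref{eq:relations}), both differentials square to zero, $\pi_\ast$ is a chain map, and
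\begin{equation}\label{eq:b}
\hat Db=-bD,\qquad\hat Db_0=-b_0D,\qquad q\pi_\ast b=[q\partial_q,D],\qquad\pi_\ast b_0=0.
\end{equation}
Let $K^0\subset K$ and $\hat K^0\subset\hat K$ be the subcomplexes given by constant forms.

\begin{lemma}\label{lemma:transfer}
The quotients $K/K^0$ and $\hat K/\hat K^0$ are acyclic.
\end{lemma}
\begin{proof}
Grade chains by codimension, with $u$ and $q$ of degree 2. The differentials have degree 1. The filtration by powers of the ideal $(u,q)$ is finite in each degree, and the associated graded differential is $\partial$.
\end{proof}

Sending $v\in\Z^n$ to $d\log z^v$ identifies $K^0$ with the algebraic forms on $(\C^\ast)^n$, with coefficients in $\C[u,q]$ and differential $u\,d+q\,dW\wedge$. So $H(K)=H(K^0)$ splits according to the degree of forms, and its top summand is $\G_L$.

\subsection{Discs}\label{section:discs}

Fix a generic $J_0$. The $J_0$-holomorphic discs of Maslov index 2 are simple \cite{lz} and regular, and $n_v$ is the degree of their boundary evaluation map. Spheres of Chern number 1 affect this map only over a subset of codimension two.

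Choose almost complex structures $J_{p,\zeta}$, for $p\in S^\infty$ and $\zeta$ in the unit disc $\D$, such that $J_{gp,\zeta}=J_{p,g\zeta}$ for $g\in S^1$. We require $J_{p,\zeta}=J_0$ for $\zeta$ near $0$ and near $\partial\D$. Let $\Delta_k\subset S^{2k+1}$ be the $2k$-cell on which the last coordinate is real and nonnegative. Orient these cells so that $\partial\Delta_k=-S^1\cdot\Delta_{k-1}$.

Represent an integral class $a\in H^\ast(M)$ by a locally finite pseudocycle $A$. Since all curves lie in a compact subdomain, ordinary pseudocycles in its double suffice; see \cite{zi}. Let $\M^{k,d}_\gamma(A)$ be the space of pairs $(p,w)$, where $p\in\Delta_k$ and $w:(\D,\partial\D)\to(M,L)$ is a $J_p$-holomorphic map of Maslov index $2d$ and boundary class $\gamma$, with $w(0)\in A$. We do not divide by reparametrizations. Its dimension is $n+2d+2k-|a|$.

Lift the path $t\mapsto w(e^{2\pi it})$ to $\tilde w:[0,1]\to\R^n$, and define the \textit{centre of mass}
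\begin{equation}
c(w)=\int_0^1\tilde w(t)\,dt\ \in\ \R^n/\Z^n=L.
\end{equation}
It has two properties.
\begin{itemize}
\item[(C1)] Precomposing $w$ with the rotation $e^{2\pi is}$ changes $c(w)$ by $s\gamma$.
\item[(C2)] Suppose that $w_i$ Gromov converges to a main component $w$, with bubble trees of boundary classes $v_l$ attached at the points $e^{-2\pi is_l}$. Then $c(w_i)\to c(w)+\sum_ls_lv_l$.
\end{itemize}
The first is a change of variable. For the second, suitable lifts are uniformly bounded and converge almost everywhere to $\tilde w$ plus a step function, which jumps by $v_l$ at $t=1-s_l$. Thus \textit{the limit of $c$ depends on the bubbles only through their positions and boundary classes.}

We use only the usual transversality and gluing theorems \cite{ms,bc}. Since $J$ depends on the domain and $S^1$ acts freely on $S^\infty$, all nonconstant discs are regular for generic $J$. On the universal moduli space, $c$ and the evaluation maps at finitely many points are jointly submersive. Indeed, an element of the cokernel of the constrained problem vanishes on an open set where $J$ can be varied, and hence everywhere by unique continuation. Constant discs are always regular, and the conditions on them are made transverse by moving $A$ and $J_0$. There are countably many rational simplices, so for generic choices all the spaces below are transverse to all of them. Define
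\begin{equation}
X(A)=\sum_{k,d,\gamma}u^kq^dz^\gamma\,c_\ast\M^{k,d}_\gamma(A).
\end{equation}

\begin{lemma}\label{lemma:cycle}
$X(A)$ is a cycle in $K$ of degree $|a|$, and its class depends only on $a$.
\end{lemma}
\begin{proof}
Only spaces of dimension at most $n$ contribute, so $k+d\le|a|/2$. By Gromov compactness, finitely many $\gamma$ occur.

Let $P$ be a rational simplex for which $c^{-1}(P)$ has dimension at most one, and consider a Gromov limit in this space. Discard all bubbles, except for a chain of spheres joining the main component to $A$ if there is one, and replace those spheres by simple ones. Sphere bubbling lowers the dimension by at least two, by monotonicity. A bubble tree of Maslov index $\mu\ge2$ on the boundary lowers it by $\mu$, and by (C2) gives back at most one parameter, its position. So the zero-dimensional spaces are finite, and the only bubbling in the one-dimensional spaces is that of a single disc of Maslov index 2.

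Near such a configuration, gluing makes the compactified moduli space a topological manifold with boundary, and $c$ is continuous on it by (C2). So the signed number of ends is the local intersection number of this face with $P$. The attaching point is a regular value of the boundary evaluation map, so the signed number of possible bubbles of class $v$ is $n_v$. The face therefore contributes $-n_v\ell_v\,c_\ast\M^{k,d-1}_{\gamma-v}(A)$ to the boundary. The sign is universal, and we take it as our convention for the overall sign of $W$.

By (C1), the face $p\in\partial\Delta_k$ contributes $-\ell_\gamma\,c_\ast\M^{k-1,d}_\gamma(A)$. The remaining ends lie over $\partial P$. Together these statements say that $DX(A)=0$.

Apply the same analysis to a generic path of data $(J_0,J)$, or to a bordism of pseudocycles. It gives an element of $K$ whose differential is the difference of the two cycles.
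\end{proof}

For even $a$, let $\rho_L(a)\in\G_L$ be the top component of $[X(A)]$, and extend linearly. Classes of odd degree have no top component.

\begin{proof}[Proof of Theorem \ref{theorem:rho}(i)]
A Hamiltonian diffeomorphism transports all the data and acts trivially on $H^\ast(M)$, so invariance follows from Lemma \ref{lemma:cycle}. Modulo $q$, only constant discs contribute. For $k>0$ they give zero, because $c$ factors through a space of smaller dimension. So $X(A)\equiv A\cap L$. This is a cycle of codimension $|a|$ in the summand $\gamma=0$, where $D\equiv\partial$. Its top component is $a(\pt)$.
\end{proof}

\subsection{Compatibility with connections}

Let $Y\subset M\setminus L$ be the zero set of a generic section of $\Lambda^n_\C TM$ that restricts to a volume element along $L$. It represents $c_1$, and has intersection number $d$ with any disc of Maslov index $2d$.

Consider triples $(p,w,\zeta)$ with $(p,w)\in\M^{k,d}_\gamma(A)$, $0<|\zeta|<1$ and $w(\zeta)\in Y$. Orient this space using the complex orientation of $\D$ and the coorientation of $Y$. Map it to $\hat L$ by $(s,c(w))$, where $\zeta=|\zeta|e^{-2\pi is}$. Summing with the weights $u^kq^dz^\gamma$ gives $\hat X\in\hat K$.

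\begin{lemma}\label{lemma:divisor}
Let $Y\star_qA$ be the usual combination of pseudocycles representing $c_1\star_qa$, defined using $J_0$. Then
\[\pi_\ast\hat X=q\partial_qX(A),\qquad\hat D\hat X=-q\,bX(A)+b_0X(Y\star_qA).\]
\end{lemma}
\begin{proof}
Forgetting $\zeta$ has degree $d$, which gives the first equation. For the second, we list the faces of codimension one.

The face $p\in\partial\Delta_k$ gives the sweep $\ell_{(1,\gamma)}$, since rotating the domain also moves $\zeta$. A Maslov index 2 bubble, with $\zeta$ remaining on the main component, gives the sweep $\ell_{(0,v)}$. These two faces account for $\hat D-\partial$.

If $\zeta\to\partial\D$, then $\zeta$ lands on a bubble, because $Y\cap L=\emptyset$. In codimension one this bubble is a Maslov index 2 disc. It has intersection number 1 with $Y$ and is attached at $e^{-2\pi is}$. By (C2), this face contributes $-q\,bX(A)$. Its sign is that of the preceding face, since forgetting $\zeta$ maps both to the bubbling face of $\M^{k,d}_\gamma(A)$.

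If $\zeta\to0$, the limit is either a disc with $w(0)\in Y\cap A$, or a disc with a $J_0$-sphere attached at $0$ that meets $Y$ and $A$. In both cases $\zeta$ is a normal coordinate to the stratum, so $s$ is arbitrary. The inner boundary of a punctured disc runs in the direction of increasing $s$. This face therefore contributes $b_0X(Y\star_qA)$.

Finally, $\zeta$ may land on a sphere bubble attached away from $0$. If that bubble has Chern number 1, the main component must meet the codimension two locus swept out by such spheres, so its position adds no parameter. If the Chern number is larger, the dimension drops by at least four and $s$ gives back one. In either case the codimension is at least two. All other degenerations are excluded as in Lemma \ref{lemma:cycle}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:rho}(ii)]
By Lemma \ref{lemma:transfer}, write $X(A)=X^0+D\sigma$ and $X(Y\star_qA)=X^1+D\tau$ with $X^0,X^1\in K^0$. Put $\tilde X=\hat X-q\,b\sigma+b_0\tau$. Lemma \ref{lemma:divisor} and (\ref{eq:b}) give
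\[\hat D\tilde X=-q\,bX^0+b_0X^1,\qquad\pi_\ast\tilde X=q\partial_qX^0+D(q\partial_q\sigma).\]
So $\tilde X$ is a cycle modulo $\hat K^0$. By Lemma \ref{lemma:transfer}, it differs by a boundary from some $X'+e\wedge X''\in\hat K^0$. The second equation shows that $X'-q\partial_qX^0$ is a boundary in $K$, and hence in $K^0$.

On $\hat K^0$ we have $\hat D=D+u\,e\wedge$. The $e$-component of the first equation is therefore
\[uX'-DX''=-qWX^0+X^1.\]
Taking top components gives $\rho_L(c_1\star_qa)=(uq\partial_q+qW)\rho_L(a)$. The Leibniz rule extends this to $H^\ev(M)[u,q]$.
\end{proof}

\subsection{The Cardy relation}

\begin{proof}[Proof of Theorem \ref{theorem:rho}(iii)]
Use the same $J_0$ for both tori. Form the complex $K_{12}$ of chains on $L_1\times L_2$, with two sets of $z$-variables and the variables $u_1,u_2,q$. Its differential is the sum of $\partial$ and the sweep terms of the two factors. Define $\hat K_{12}$ in the same way on $\R/\Z\times L_1\times L_2$, using $u_1\ell_{(1,\gamma_1,0)}+u_2\ell_{(1,0,\gamma_2)}$ for the $u$-terms. Lemma \ref{lemma:transfer} holds for both complexes, and $b_0$ anticommutes with the differentials.

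For a pseudocycle $B$ in $M\times M$, define $X_{12}(B)\in K_{12}$ using pairs of discs $(p_1,w_1)$, $(p_2,w_2)$ with $(w_1(0),w_2(0))\in B$. Lemma \ref{lemma:cycle} holds with the same proof.

Now restrict the test chains to products $P_1\times P_2$. This restriction commutes with the differential and is the identity on constant forms. By the K\"unneth theorem and the proof of Lemma \ref{lemma:transfer}, it is a quasi-isomorphism. It takes $X_{12}(A_1\times A_2)$ to the product of $X(A_1)$ and $X(A_2)$. So, for the diagonal $\Delta\subset M\times M$, the top component of $[X_{12}(\Delta)]$ is
\[\pm\sum_\alpha\rho_{L_1}(a_\alpha)\otimes\rho_{L_2}(a_\alpha').\]

For $0<|\zeta|<1$, consider the annulus $\Sigma_\zeta=\{(\zeta_1,\zeta_2)\in\D^2:\zeta_1\zeta_2=\zeta\}$. Its boundary circle $|\zeta_i|=1$ is parametrized by $\zeta_i$. Choose a generic family $J(p_1,p_2,\zeta_1,\zeta_2)$, equivariant under $S^1\times S^1$. We require it to restrict to the two given families on the coordinate axes, and to equal $J_0$ near $(0,0)$ and near $\partial(\D^2)$.

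Consider holomorphic maps $\Sigma_\zeta\to M$ with $p_i\in\Delta_{k_i}$, which send the $i$-th boundary circle to $L_i$ and whose core circle is contractible in $M$. Capping the core shows that a map of Maslov index $2d$ has area $d$. Such maps are nonconstant, hence regular. Orient the moduli spaces by pinching the core. Map them to $\R/\Z\times L_1\times L_2$ by $s$ and the two centres of mass, where $\zeta=|\zeta|e^{-2\pi is}$. Their dimension is $2d+2+2k_1+2k_2$, so the sum with weights $u_1^{k_1}u_2^{k_2}q^dz_1^{\gamma_1}z_2^{\gamma_2}$ is a finite sum $\hat X\in\hat K_{12}$.

A map from $[0,T]\times S^1$ joining $L_1$ to $L_2$ has energy at least a constant times $\mathrm{dist}(L_1,L_2)^2/T$. Since $L_1\cap L_2=\emptyset$, for each $d$ the parameter $\zeta$ stays away from the unit circle. The faces $p_i\in\partial\Delta_{k_i}$ and the Maslov index 2 bubbles account for $\hat D-\partial$, as before. Here rotating either boundary circle moves $s$ with unit speed. The only other face is $\zeta\to0$. It consists of two discs joined at their centres, with $\zeta$ as gluing parameter. Hence
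\[\hat D\hat X=\pm\,b_0X_{12}(\Delta).\]

Let $X^0$ be a constant representative of $[X_{12}(\Delta)]$. Then $b_0X^0=e\wedge X^0$ is a boundary in $\hat K_{12}$, and hence in its constant subcomplex. There $\hat D=D+(u_1+u_2)e\wedge$. Writing $e\wedge X^0=\hat D(X'+e\wedge X'')$ gives $X^0=(u_1+u_2)X'-DX''$. Taking top components proves the claim.
\end{proof}

\subsection{Comparison with Floer cohomology}

\begin{proof}[Proof of Theorem \ref{theorem:rho}(iv)]
Specialize $K$ at $z$, $u=0$ and $q=1$, and call the resulting complex $K_z$. Since $dW(z)=0$, the constant forms have zero differential. So $H(K_z)=\Lambda(L)$, as in Lemma \ref{lemma:transfer}. The required value of $\rho_L(a)$ is the top component of the class of $X(A)$ in $H(K_z)$. We show that this class depends only on $\CO(a)$, and does so linearly.

Compute $\HF(L,z)$ using a $C^2$-small Hamiltonian and perturbation data equal to $(0,J_0)$ along the boundary. For a generator $x$, consider solutions on $\D\setminus\{1\}$ with input $x$ at the puncture, weighted by the holonomy of $z$. The formula for $c$ makes sense for a boundary path that is not closed. It is continuous under strip breaking, and it still satisfies (C2). Let $\Psi(x)$ be the image of this moduli space under $c$. The faces are strip breaking and Maslov index 2 bubbling, as in Lemma \ref{lemma:cycle}. So $\Psi$ induces a linear map $\HF(L,z)\to H(K_z)$.

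Glue the disc defining $\CO(a)$ into the puncture. The result is a parametrized disc with a Hamiltonian term and an interior point constrained to $A$. Move this point to the origin while switching off the Hamiltonian term. The parametrized moduli space gives $\Psi(\CO(a))=[X(A)]$, up to a sign independent of the even class $a$. If $\CO(a)=\chi(a)\CO(1)$, it follows that $[X(A)]=\chi(a)[X(M)]=\chi(a)[L]$.
\end{proof}

\section{Applications}\label{section:app}

\subsection{The subspace occupied by a torus}

Set $u=\pm1$ and extend scalars to $\C(q)$, obtaining maps $\rho^\pm_L$. Let $V_L^\pm\subset H_\ev(M)\otimes\C(q)$ be the annihilator of $\ker\rho_L^\pm$. It consists of the compositions $\Gamma\circ\rho_L^\pm$, where $\Gamma$ is a linear functional on the target. If $\Gamma$ takes values in an extension field, the composition lies in the corresponding extension of $V^\pm_L$.

By Theorem \ref{theorem:rho}(ii), $V_L^\pm$ is $\nabla^\pm$-invariant. Let $\A_L^\pm\subset H_\ev(M)$ be its classical limit.

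\begin{proposition}\label{proposition:A}
The subspaces $\A_L^\pm$ are invariant under $c_1\cap$ and have the following properties.
\begin{itemize}
\item[(1)] If $L_1$ and $L_2$ are disjoinable, then $\langle\A^+_{L_1},\A^-_{L_2}\rangle=0$.
\item[(2)] $\pt\in\A_L^\pm$.
\item[(3)] If $W_L$ has a nondegenerate critical point, then $\langle\A^+_L,\A^-_L\rangle\neq0$.
\end{itemize}
\end{proposition}
\begin{proof}
(1) By Hamiltonian invariance we may assume that the tori are disjoint. Set $u_1=1$ and $u_2=-1$ in Theorem \ref{theorem:rho}(iii), and apply $\Gamma_1\otimes\Gamma_2$. This gives $\langle V^+_{L_1},V^-_{L_2}\rangle=0$. Now use (\ref{eq:unitary}) and (\ref{eq:limit}).

(2) The functional $\Gamma(g)=[e^{\pm qW}g]_0\in\C((q))$ kills the relations in $\G_L$ at $u=\pm1$. It satisfies $\pm q\partial_q\Gamma(g)=\Gamma\big((\pm q\partial_q+qW)g\big)$. By Theorem \ref{theorem:rho}(i) and (ii), $\Gamma\circ\rho_L^\pm$ is a flat power series with constant term $\pt$. It therefore equals $\Phi^\pm\pt$, and (\ref{eq:limit}) applies.

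(3) Near the critical point $z$, choose holomorphic coordinates with $W=W(z)+\frac12\sum y_i^2$. Write $\bigwedge_id\log z_i=h\,dy_1\wedge\dots\wedge dy_n$. Consider the formal Gaussian integral
\[\Gamma^\pm(g)=\frac1{h(0)}\exp\Big(\mp\frac1{2q}\sum_i\partial_{y_i}^2\Big)(gh)\Big|_{y=0}\ \in\ \C((q^{-1})).\]
It vanishes when $gh$ has the form $(\pm\partial_{y_i}+qy_i)f$. So it kills the image of $\pm d+q\,dW\wedge$, and descends to $\G_L$ at $u=\pm1$.

Put $x^\pm=\Gamma^\pm\circ\rho_L^\pm$, and let $\chi$ be as in Lemma \ref{lemma:morse}. For $|a|=2k$, the class $\rho_L(a)$ is represented by a homogeneous polynomial of degree $k$ in $u$ and $q$. By Theorem \ref{theorem:rho}(iv), $x^\pm(a)=q^k(\chi(a)+O(q^{-1}))$. Hence
\[\langle x^+,x^-\rangle=q^n\big(\langle\chi,\chi\rangle+O(q^{-1})\big)\neq0.\]
So the pairing of $V_L^+$ with $V_L^-$ is nonzero over $\C(q)$. Use (\ref{eq:unitary}) and (\ref{eq:limit}) again.
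\end{proof}

The proof of (2) also recovers Tonkonog's formula $G_M=[e^{qW_L}]_0$ from \cite{to}.

\subsection{Proof of Theorem \ref{theorem:main}(b)}

Regard all spaces as $\C[t]$-modules, with $t$ acting by the classical product with $c_1$. Let $B=j\big(\sum_i\A^+_{L_i}\big)\subset I$. Evaluation gives a module map
\[B\longrightarrow\bigoplus_{i=1}^r(\A^-_{L_i})^\ast.\]
By Proposition \ref{proposition:A}, $j\A^+_{L_i}$ maps nontrivially to the $i$-th summand and trivially to the others. The image is thus a direct sum of $r$ nonzero modules, and has at least $r$ Jordan blocks. The number of Jordan blocks of a nilpotent operator is the dimension of its kernel, and also of its cokernel. So it cannot increase on passing to a submodule or a quotient. Therefore $r\le\nu(M)$.\qed

\subsection{Fano manifolds}

The next lemma uses the stationary phase expansion at the positive critical point, as in Galkin--Iritani \cite{gi}.

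\begin{lemma}\label{lemma:laplace}
Let $f$ be a positive mirror of $M$, and put $F(q)=\int_{\R^n}e^{qf(e^x)}dx$ for $q<0$. Every operator $P\in\C[q,\partial_q]$ that annihilates $G_M$ annihilates $F$. Moreover, $F(q)/\big|\log|q|\big|^n$ has a positive limit as $q\to0$.
\end{lemma}
\begin{proof}
The function $f(e^x)$ is proper, with positive definite Hessian. After rescaling the variables, its unique critical point is $x=0$. Let $T$ be its value there. On the unit torus we have $\mathrm{Re}f\le T$, with equality exactly on a finite subgroup, whose translations preserve $f$.

Now $G_M$ is the average of $e^{qf}$ over the unit torus. Apply Laplace's method to $G_M$ as $q\to+\infty$, and to $F$ as $q\to-\infty$. Up to nonzero constant factors, both have the same expansion
\[e^{qT}|q|^{-n/2}\sum_{k\ge0}\beta_kq^{-k},\]
namely the formal Gaussian integral at $x=0$. These expansions can be differentiated term by term. So $PG_M=0$ implies that $e^{-qT}PF$ decays faster than any power as $q\to-\infty$.

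Write $F=\int_T^\infty e^{qt}h(t)\,dt$, where $h$ is the derivative of the volume of $\{f(e^x)\le t\}$. The function $h$ is real analytic on $(T,\infty)$. Near $T$ it is $(t-T)^{n/2-1}$ times an analytic function, by the Morse lemma. Under this transform, $\partial_q$ corresponds to multiplication by $t$, and $-q^{-1}$ to integration from $T$. For large $m$ we thus have $q^{-m}PF=\int_T^\infty e^{qt}H(t)\,dt$, where $H$ has the same two properties as $h$. By Watson's lemma, the expansion of $H$ at $T$ vanishes. So $H=0$ near $T$, and hence everywhere. Thus $PF=0$.

For the last claim, substitute $x=\big|\log|q|\big|\,y$. By dominated convergence, the limit is the volume of the set where $\langle v,y\rangle\le1$ for all exponents $v$ of $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:fano}]
Let $L$ be a monotone torus, and put $\nabla=q\partial_q+c_1\star_q$. Let $P$ be the monic operator over $\C(q)$ of least order $m$ with $P(\nabla)1\in\ker\rho_L^+$. For a flat section $x$ of $V_L^+$ we have $(q\partial_q)^i\,x(1)=x(\nabla^i1)$. So the function $x(1)$ is a solution of $P(q\partial_q)$.

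The classes $1,\nabla1,\dots,\nabla^{m-1}1$ are independent modulo $\ker\rho_L^+$, and the flat sections span $V_L^+$. Hence the functions $x(1)$ give all local solutions of $P$. By Proposition \ref{proposition:A}(2), $G_M$ is one of them. By Lemma \ref{lemma:laplace}, so is $F$. Thus, for small negative $q$,
\[F=\big(\Phi^+(q)\,q^{c_1}\alpha\big)(1)\qquad\text{for some }\alpha\in\A_L^+.\]

If $c_1^n\cap\alpha$ were zero, the right side would be $O\big(\big|\log|q|\big|^{n-1}\big)$, contradicting Lemma \ref{lemma:laplace}. So $\alpha$ has a nonzero component in $H_{2n}(M)$, that is, $\langle\alpha,\pt\rangle\neq0$. For any monotone torus $L'$ we have $\pt\in\A^-_{L'}$. By Proposition \ref{proposition:A}(1), $L$ and $L'$ are not disjoinable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:fano}]
Positive mirrors are known in each case.
\begin{itemize}
\item For a toric Fano manifold, take the sum of the monomials given by the rays of the fan. This is Givental's theorem; see \cite[Corollary C.2]{ccgk}.
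\item For del Pezzo surfaces, take the potentials in \cite[Table 1]{pt}, which have the right periods by \cite{to}.
\item For complete intersections, take the Laurent polynomials of \cite{pr}, shifted by a constant if the index is one.
\item For Grassmannians, take the Eguchi--Hori--Xiong polynomial \cite{mr}.
\item For the threefolds, take the Minkowski polynomials of \cite{ccgk}.
\end{itemize}
The quantum period is multiplicative, so a sum of positive mirrors in separate variables is a positive mirror of the product.
\end{proof}

\subsection{Examples}\label{section:examples}

\paragraph{Blow-ups of $\C^n$.} Let $M$ be the monotone blow-up of $\C^n$ at $k$ points, with exceptional divisors $E_i$. It is the completion of a Lefschetz domain, and Theorem \ref{theorem:li} gives $r\le k(n-1)$. The space $I$ has basis $E_i^l$ with $1\le l\le n-1$, and $c_1=-(n-1)\sum_iE_i$. So $\nu(M)=k$ and we may take $N=n-1$. Both parts of Theorem \ref{theorem:main} give $r\le k$. The $k$ disjoint tori of \cite[Lemma 4.1]{li} show that this is sharp in every dimension.

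\paragraph{Negative line bundles.} Let $M$ be a monotone negative line bundle over a closed K\"ahler manifold $B$, with $c_1(M)$ a K\"ahler class on $B$. The hard Lefschetz theorem gives $\nu(M)\le\max_kb_{2k}(B)$. So Theorem \ref{theorem:main}(b) bounds $r$ by a single Betti number, whatever the quantum cohomology of $B$ may be.

For an example where (b) is much stronger than (a), blow up $\mathcal{O}(-2)\to\mathbb{CP}^{n-1}$ at $k$ points of its end, with $n\ge3$. Then $c_1$ is primitive, and \cite{li} gives $\dim\SH^0(M)=n-2+k(n-1)$. On the other hand, $\nu(M)=k+1$.

\paragraph{The hypotheses.} In $T^2\times S^2$, the products of parallel circles with the equator form an infinite family of disjoint monotone tori, with $m_0\neq0$ and nonzero Floer cohomology. Their critical points are degenerate. So the assumption on critical points in Theorem \ref{theorem:main}(b), and the assumption on $M$ in Theorem \ref{theorem:fano}, cannot simply be deleted. The restriction to tori in Theorem \ref{theorem:fano} is also needed: Oakley--Usher \cite{ou} found displaceable monotone Lagrangians of other topological types in $\mathbb{CP}^n$.

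\end{document}
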